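\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}

\title[Ultrahyperbolic Schr\"odinger Equation]
{Large Data Scattering for the Cubic Ultrahyperbolic Schr\"odinger Equation in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\numberwithin{equation}{section}

\section{Introduction}

This paper deals with the initial value problem (IVP)
\begin{equation}
\label{ivp}
\begin{cases}
i\partial_tu+\partial_{x_1}^2u-\partial_{x_2}^2u=\pm|u|^2u,\\
u(0)=u_0,
\end{cases}
\end{equation}
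where $(x_1,x_2)\in\rr^2$, $t\in\rr$, and $u_0\in L^2(\rr^2)$ has arbitrary size.

We shall prove that every solution is global and scatters.

Equation \eqref{ivp}, also called the hyperbolic NLS, describes the envelope of a train of
gravity waves on deep water, see \cite{Za}, \cite{To1} and the survey \cite{SaWa}.
It is the basic example of a Schr\"odinger equation whose second order part is
non-degenerate but not elliptic.

For such equations the local theory is well developed. Kenig, Ponce and Vega \cite{KePoVe1}
treated derivative nonlinearities. Kenig, Ponce, Rolvung and Vega \cite{KePoRoVe} solved,
for short times, the general quasilinear problem
$$
\partial_tu=-i\partial_{x_j}\big(a_{jk}(x,t,u,\bar u,\nabla u,\nabla\bar u)\partial_{x_k}u\big)
+\text{lower order terms}
$$
with large non-trapping data. Pineau and Taylor \cite{PiTa} lowered the regularity and decay
required there to the level reached in the elliptic case in \cite{MaMeTa}.
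For cubic interactions and small data, global solutions were constructed by
Ifrim, Pineau and Tataru \cite{IfPiTa}.

Much less is known about large solutions at large times, and the difficulty is already
present in \eqref{ivp}. The conserved mass $\|u\|_2^2$ is scale invariant, while the energy
$$
\int\Big(|\partial_{x_1}u|^2-|\partial_{x_2}u|^2\pm\frac12|u|^4\Big)\,dx_1dx_2
$$
controls no norm. For the elliptic counterpart of \eqref{ivp}, Dodson proved scattering for all
$L^2$ data in the defocusing case \cite{Do2}, and below the mass of the ground state in the
focusing case \cite{Do1}; see \cite{KiTaVi} for radial data and \cite{Wa} for a recent new proof
of the defocusing result. In the non-elliptic setting, Nachman, Regev and Tataru \cite{NaReTa}
obtained scattering in $L^2$ for the defocusing Davey--Stewartson II equation by means of its
complete integrability.

Concerning \eqref{ivp} itself, Ghidaglia and Saut gave the local and small data theory
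\cite{GhSa1} and showed that there are no localized travelling waves \cite{GhSa2}.
Totz \cite{To2} proposed an approach to global existence for regular data. It does not address
$L^2$ data, uniform bounds or scattering, and it is not used here.
Global wellposedness and scattering for all data in $L^2$ is stated as a conjecture by
Dodson, Marzuola, Pausader and Spirn \cite{DoMaPaSp}, who developed the concentration
compactness theory of the problem, following work of Rogers and Vargas \cite{RoVa}.

To quote their estimate, we pass to the null coordinates $x=(x_1+x_2)/2$, $y=(x_1-x_2)/2$.
The map $u\mapsto\bar u(t,x,-y)$ exchanges the two signs, so it is enough to study
\begin{equation}
\label{eq}
i\partial_tu+\partial_x\partial_yu=F(u),\qquad F(u)=|u|^2u.
\end{equation}
Let $S(t)=e^{it\partial_x\partial_y}$, and let $G$ be the group of unitary maps
\begin{equation}
\label{group}
g\phi(x,y)=(\alpha\beta)^{-1/2}e^{i(\theta+x\xi_0+y\eta_0)}
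\phi\Big(\frac{x-x_0}{\alpha},\frac{y-y_0}{\beta}\Big),\qquad\alpha,\beta>0.
\end{equation}

\begin{theorem}[{\cite[Section 4]{DoMaPaSp}, see also \cite{RoVa}}]
\label{refined}
There exist $\psi\in\mathcal S(\rr^2)$ and $\vartheta\in(0,1)$ such that for all $\phi\in L^2(\rr^2)$
$$
\|S(t)\phi\|_{L^4(\rr^3)}\leq C\|\phi\|_2^{1-\vartheta}
\sup_{t\in\rr,\;g\in G}|\la S(t)\phi,g\psi\ra|^{\vartheta}.
$$
\end{theorem}

The next theorem settles the conjecture.

\begin{theorem}
\label{main}
Let $s\geq0$ and $u_0\in H^s(\rr^2)$. For either sign, the IVP \eqref{ivp} has a unique solution
$$
u\in C(\rr:H^s(\rr^2))\cap L^4(\rr^3).
$$
It satisfies
\begin{equation}
\label{bounds}
\|u\|_{L^4(\rr^3)}\leq C(\|u_0\|_2),\qquad
\sup_{t\in\rr}\|u(t)\|_{H^s}\leq C(s,\|u_0\|_2)\|u_0\|_{H^s}.
\end{equation}
Moreover, there exist $u_\pm\in H^s(\rr^2)$ such that
$$
\lim_{t\to\pm\infty}\big\|u(t)-e^{it(\partial_{x_1}^2-\partial_{x_2}^2)}u_\pm\big\|_{H^s}=0.
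$$
\end{theorem}

\underline{Remarks} No smallness, symmetry or decay is assumed. Although \eqref{ivp} is focusing
in one of the two variables, there is no threshold mass.

The proof is by contradiction and gives no explicit constants in \eqref{bounds}.
Apart from classical real and complex analysis, it relies only on the standard local theory and on
Theorem \ref{refined}.

\vskip.1in

Let us describe the argument. Following the scheme of Kenig and Merle \cite{KeMe}, in its mass
critical form \cite{TaViZh}, \cite{KiTaVi}, we obtain in Section 2 a minimal counterexample whose
orbit is compact modulo $G$. In contrast with the elliptic case it has two independent widths,
$\alpha(t)$ in $x$ and $\beta(t)$ in $y$. It is excluded in three steps.

First, after a Fourier transform in $y$, \eqref{eq} becomes a transport equation in $x$ with
velocity $\eta$, whose source conserves mass and momentum at each point $(t,x)$.
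In Section 3 we build for it an interaction potential of the kind used by Glimm \cite{Gl} and
Bony \cite{Bo}. It is a relative of the interaction Morawetz identities of \cite{CKSTT},
\cite{PlVe}, \cite{IfTa}, but it is bounded on $L^2$ and absorbs its own errors, so that no long
time Strichartz estimate is needed. It forces $\alpha$ and $\beta$ to vary geometrically.
In Section 4 we deduce that the solution is analytic and decays exponentially, and that one width
grows while the other shrinks, as in the example $\alpha=e^t$, $\beta=e^{-t}$.

This last scenario has no elliptic analogue, and it is compatible with the convexity given by the
virial identities. The second step, in Section 5, uses that the solution emits no radiation to
show that it is holomorphic in $x$ in a sector, and not only in a strip. We combine the parameter
trick for analyticity (see \cite{An}) with estimates in which $x$ is the evolution variable
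(as in \cite{IoKe}), in a weighted norm like that of \cite{CaWe}.

The third step, in Section 6, is a uniqueness theorem. Results such as \cite{KePoVe2} require much
more than exponential decay. Instead, we restrict the Fourier transform $\hat u(t,\xi,\eta)$, with
$\xi$ complex, to the surfaces
$$
t=-\lambda\,\frac{\re\,(-i\xi)^p}{\im\xi},\qquad\lambda>0,
$$
where $p$ is slightly larger than $1$. On them \eqref{eq} becomes a $\bar\partial$-equation in
$\xi$, with bounds uniform in $\eta$. Letting $\lambda$ decrease, we continue $\hat u$ to the
whole upper half plane, and the Phragm\'en--Lindel\"of theorem gives $u\equiv0$.

\section{The critical solution}

We write $\hat u$ for the unitary Fourier transform in $(x,y)$ and $\tilde u$ for the one in $y$
alone. Also, $\la s\ra=(1+|s|^2)^{1/2}$, $[s]=\min(1,|s|)$, and
$$
\|u\|_{Z(J)}=\|u\|_{L^\infty(J:L^2)}+\|u\|_{L^4(J\times\rr^2)}.
$$
If $u$ solves \eqref{eq} with data $\phi$, then the solution with data $g\phi$ is
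\begin{equation}
\label{sym}
(\alpha\beta)^{-1/2}e^{i(\theta+x\xi_0+y\eta_0-t\xi_0\eta_0)}
u\Big(\frac t{\alpha\beta},\frac{x-x_0-t\eta_0}\alpha,\frac{y-y_0-t\xi_0}\beta\Big).
\end{equation}
The time reversal $u\mapsto\bar u(-t)$ and the exchange of $x$ and $y$ are symmetries as well.

The group $S(t)$ satisfies the same Strichartz estimates as $e^{it\Delta}$, see \cite{GhSa1}.
They have the following standard consequences (see \cite{Ca}, \cite{TaViZh}).

(L1) \underline{Local existence.} Each datum in $L^2$ generates a unique maximal solution
$u\in C(I:L^2)\cap L^4_{loc}(I:L^4)$. Mass is conserved and $H^s$ regularity persists. If the $L^4$
norm is finite near an endpoint of $I$, then that endpoint is infinite. Instead of a datum one may
prescribe the limit of $S(-t)u(t)$ at $+\infty$ or at $-\infty$.

(L2) \underline{Stability.} Let $v$ solve \eqref{eq} on $J\ni t_0$ up to an error $e$, with
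$\|v\|_{Z(J)}\leq A$. If $\delta=\|u(t_0)-v(t_0)\|_2+\|e\|_{L^{4/3}(J\times\rr^2)}$ is small in
terms of $A$, then $u$ exists on $J$ and $\|u-v\|_{Z(J)}\leq C(A)\delta$.

Since $\widetilde{S(t)\phi}(x,\eta)=\tilde\phi(x-t\eta,\eta)$, we also have the smoothing identity
\begin{equation}
\label{smooth}
\iint|S(t)\phi(x,y)|^2\,dy\,dt=\iint|\eta|^{-1}|\hat\phi|^2\,d\xi\,d\eta .
\end{equation}

Let $M$ be the supremum of the numbers $M'$ such that the solutions of mass at most $M'$ have
uniformly bounded $L^4$ norms. By (L2), $M>0$. It suffices to prove that $M=\infty$. Indeed,
this gives the first bound in \eqref{bounds}. The rest of Theorem \ref{main} then follows as usual,
by splitting $\rr$ into intervals where the $L^4$ norm is small and applying the Strichartz
estimates and the fractional Leibniz rule. \emph{From now on we assume that $M<\infty$.}

The reduction in this section is standard (compare \cite{TaViZh}, \cite{DoMaPaSp}). We include it
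in order to have the precise form that we need.

\begin{lemma}
\label{ps}
Let $u_n$ be maximal solutions with $\limsup\|u_n(0)\|_2^2\leq M$, whose $L^4$ norms on $t\leq0$
and on $t\geq0$ both tend to $\infty$. Then, along a subsequence and for some $g_n\in G$,
$g_nu_n(0)$ converges in $L^2$.
\end{lemma}

\begin{proof}
By (L2), $\|S(t)u_n(0)\|_{L^4}\geq c$. By Theorem \ref{refined}, after applying symmetries and
moving the initial time to a suitable $s_n$, we may assume that
$$
u_n(s_n)=S(s_n)(\phi+r_n),\quad\phi\neq0,\quad r_n\rightharpoonup0,\quad s_n\to s\in[-\infty,\infty].
$$
Suppose that $\|r_n\|_2\geq c$. Then $\phi$ and $r_n$ have mass at most $M-c'$ for large $n$. Let
$U$ be the solution with $S(-t)U(t)\to\phi$ as $t\to s$, and $R_n$ the one with
$R_n(s_n)=S(s_n)r_n$. They are global, with bounded Strichartz norms. In particular $F(R_n)$ is
bounded in $L^1(\rr:L^2)$. By \eqref{smooth} in both variables, Duhamel's formula and the
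Aubin--Lions lemma, $R_n$ is precompact in $L^2_{loc}(\rr^3)$. Any limit $R$ is in $L^4$ and
satisfies $R(t)=-i\int_s^tS(t-t')F(R)\,dt'$, so $R=0$. Thus $R_n\to0$ in $L^q_{loc}$ for $q<4$,
and hence
$$
\|F(U+R_n)-F(U)-F(R_n)\|_{L^{4/3}(\rr^3)}\to0.
$$
By (L2), $u_n$ is bounded in $L^4$, a contradiction. So $r_n\to0$. Finally $s$ is finite, since
otherwise $S(t)\phi$ would be small in $L^4$ on one side of $s_n$, and (L2) would again bound $u_n$
on that side.
\end{proof}

Let $\mathcal M$ be the set of data of mass $M$ whose solutions have infinite $L^4$ norm in both time
directions. By Lemma \ref{ps}, (L2) and the definition of $M$, it is nonempty, closed, and invariant
under the flow and the symmetries. By Lemma \ref{ps} again, finitely many closed balls of radius
$\sqrt M/2$ centered in $\mathcal M$ meet all the $G$-orbits in $\mathcal M$. Their union intersects
$\mathcal M$ in a compact set, because
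\begin{equation}
\label{proper}
g_n\phi\rightharpoonup0\quad\text{whenever $g_n$ leaves every compact subset of $G$.}
\end{equation}
Therefore solutions of the following type exist.

\begin{definition}
A critical solution is a maximal solution $u:I\to\mathcal M$, together with a partition of $I$ into
intervals $I_j=[t_j,t_{j+1}]$, $j\in\zz$, with $\|u\|_{L^4(I_j\times\rr^2)}=1$, and elements
$g_j\in G$ such that $\{g_j^{-1}u(t_j)\}$ is precompact in $L^2$.
\end{definition}

We denote by $\alpha_j,\beta_j,x_j,y_j,\xi_j,\eta_j$ the parameters of $g_j$ in \eqref{group}, and by
$v_j$ the solution with $v_j(0)=g_j^{-1}u(t_j)$. Constants may depend on $u$, but never on $j$.
From (L2), \eqref{sym} and \eqref{proper} we get three properties.

(C1) Fix $n$, and restrict $v_j$ to the times corresponding to $I_{j-n}\cup\dots\cup I_{j+n}$. The
values of these functions lie in a compact subset of $L^2(\rr^2)$. Extended by zero, the functions
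form a precompact subset of $L^4(\rr^3)$.

(C2) One has $|I_j|\sim\alpha_j\beta_j$, $\alpha_{j+1}\sim\alpha_j$, $\beta_{j+1}\sim\beta_j$, and
$$
\begin{aligned}
&|\xi_{j+1}-\xi_j|\leq C/\alpha_j,&&\big|x_{j+1}-x_j-\eta_j|I_j|\big|\leq C\alpha_j,\\
&|\eta_{j+1}-\eta_j|\leq C/\beta_j,&&\big|y_{j+1}-y_j-\xi_j|I_j|\big|\leq C\beta_j.
\end{aligned}
$$

(C3) For any sequence $j_n$, a subsequence of $v_{j_n}$ converges to a critical solution whose
widths are $\lim_n\alpha_{j_n+j}/\alpha_{j_n}$ and $\lim_n\beta_{j_n+j}/\beta_{j_n}$.

\section{The interaction estimate}

A positive sequence $(N_j)_{j\in\zz}$ will be called \emph{expanding} if
$N_i\leq Ce^{-c(j-i)}N_j$ for all $i\leq j$, and \emph{contracting} if $(1/N_j)$ is expanding.
This section is devoted to the following result.

\begin{proposition}
\label{mono}
There is a critical solution with $x_j=y_j=\xi_j=\eta_j=0$ for which each of the sequences
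$(\alpha_j)$, $(\beta_j)$ is either expanding or contracting.
\end{proposition}

For a solution $u$ of \eqref{eq} set $f(t,x,\eta)=|\tilde u(t,x,\eta)|^2$. Then
\begin{equation}
\label{kinetic}
\partial_tf+\eta\,\partial_xf=2\im\big(\overline{\tilde u}\,\widetilde{F(u)}\big).
\end{equation}
We estimate the right side at a fixed point $(t,x)$. Let $\omega(p)=p/\la p\ra$ and
$d(p)=p\,\omega(p)\sim|p|[p]$. For $\varphi=\varphi(y)\in H^\infty(\rr)$ and $m$ real, define
$$
\Lambda_m(\varphi)=2\im\int m\,\overline{\tilde\varphi}\,\widetilde{F(\varphi)}\,d\eta,\qquad
D(\varphi)=\iint d(\eta-\eta')|\tilde\varphi(\eta)\tilde\varphi(\eta')|^2d\eta\,d\eta'.
$$
Let $D_\delta(\varphi)$ be the part of the last integral where $|\eta|,|\eta'|\geq\delta/2$.

\begin{lemma}
\label{quad}
If $m$ is affine, then $\Lambda_m=0$. If $m\in C_b^2(\rr)$ and $0<\delta<1$, then
$$
|\Lambda_m(\varphi)|\leq C\|m\|_{C^2}\big(\delta D(\varphi)+\delta^{-1}D_\delta(\varphi)\big).
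$$
\end{lemma}

\begin{proof}
Symmetrizing in the four frequencies, we find
$$
\Lambda_m=-\frac1{4\pi}\im\iiint m^\sharp\,\tilde\varphi(\eta)\,
\overline{\tilde\varphi(\eta+p)\tilde\varphi(\eta+q)}\,\tilde\varphi(\eta+p+q)\,d\eta\,dp\,dq,
$$
where $m^\sharp=m(\eta)-m(\eta+p)-m(\eta+q)+m(\eta+p+q)$. This symbol vanishes for affine $m$, and
$|m^\sharp|\leq4\|m\|_{C^2}[p][q]$. With $B(\eta,p)=|\tilde\varphi(\eta)\tilde\varphi(\eta+p)|$, the
symmetry in $p,q$ leaves us with
$$
\iiint_{|q|\leq|p|}[p]^2B(\eta,p)B(\eta+q,p)\,d\eta\,dp\,dq.
$$
For each $p$, the values of $q$ with $|q|\leq\delta$ or $|p|-|q|\leq\delta$ form a set of measure at
most $4\delta$. Since $[p]^2\leq Cd(p)$, they contribute at most $C\delta D$, by the Cauchy--Schwarz
inequality in $\eta$.

For the other values of $q$, the four frequencies are at mutual distances larger than $\delta$, so
at most one of them lies in $[-\delta/2,\delta/2]$. Hence one of the two factors $B$, call it $B_2$,
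has both of its frequencies outside that interval. We use $B_1B_2\leq\delta B_1^2+\delta^{-1}B_2^2$
and $\int_{|q|\leq|p|}[p]^2dq\leq Cd(p)$ to conclude.
\end{proof}

Given $K>0$ and $\eta_*\in\rr$, put
$$
\mu(t)=\iint\Big[\frac{\eta-\eta_*}K\Big]f(t,x,\eta)\,dx\,d\eta,
$$
and let $\nu(t)$ be the infimum of this quantity over all $\eta_*$.

\begin{lemma}
\label{glimm}
There exist $\epsilon_0,C>0$, depending only on $M$, with the following property. Let $u$ be a solution
of mass at most $M$ on $J=[T_1,T_2]$ with $\bar\mu=\sup_J\mu<\epsilon_0$. Then
\begin{equation}
\label{ga}
\int_J\iiint Kd\Big(\frac{\eta-\eta'}K\Big)f(t,x,\eta)f(t,x,\eta')\,d\eta\,d\eta'dx\,dt
\leq C\big(\nu(T_1)+\nu(T_2)\big),
\end{equation}
and for every real $m\in C_b^2(\rr)$
\begin{equation}
\label{gb}
\Big|\iint m\Big(\frac{\eta-\eta_*}K\Big)\big(f(T_2)-f(T_1)\big)dx\,d\eta\Big|
\leq C\|m\|_{C^2}\,\bar\mu^{1/4}\big(\mu(T_1)+\mu(T_2)\big).
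\end{equation}
\end{lemma}

\begin{proof}
By \eqref{sym} we may take $K=1$, $\eta_*=0$. By (L2) and Fatou's lemma we may assume that
$u(t)\in H^\infty$, and that $u\neq0$. Let $0\leq\chi\leq1$ vanish for $|\eta|\leq\delta/4$ and equal $1$
for $|\eta|\geq\delta/2$, with $\|\chi\|_{C^2}\leq C\delta^{-2}$. Then $\iint\chi f\leq4\bar\mu/\delta$.
Define
$$
W(\eta,\eta')=\omega(\eta-\eta')\big(1+\delta^{-2}\chi(\eta)\chi(\eta')\big),
$$
$$
\mathcal I(t)=\frac12\iiiint\operatorname{sgn}(x-x')W(\eta,\eta')f(t,x,\eta)f(t,x',\eta'),
$$
$$
\mathcal D(t)=\int(D+\delta^{-2}D_\delta)(u(t,x,\cdot))\,dx.
$$
By \eqref{kinetic} and the antisymmetry of $W$,
$$
\begin{aligned}
\mathcal I'(t)&=\iiint(\eta-\eta')W(\eta,\eta')f(t,x,\eta)f(t,x,\eta')\,d\eta\,d\eta'dx\\
&\quad+\iiint\operatorname{sgn}(x-x')\Lambda_{W(\cdot,\eta')}(u(t,x,\cdot))f(t,x',\eta')\,dx\,dx'd\eta'.
\end{aligned}
$$
The first term is at least $\mathcal D$. Since
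$\|W(\cdot,\eta')\|_{C^2}\leq C(1+\delta^{-4}\chi(\eta'))$, Lemma \ref{quad} bounds the second by
$C(M\delta+\delta^{-4}\bar\mu)\mathcal D$. So there are $C_1\geq1$ and $\delta_0=\delta_0(M)<1$ such that
\begin{equation}
\label{monot}
\mathcal I'\geq\mathcal D/2\qquad\text{whenever}\qquad C_1\bar\mu^{1/4}\leq\delta\leq\delta_0.
\end{equation}
Take $\epsilon_0=(\delta_0/C_1)^4$. The inequality
$|\omega(\eta-\eta')|\leq[\eta-\eta_1]+[\eta'-\eta_1]$, valid for any $\eta_1$, gives both
$$
|\mathcal I|\leq(1+\delta^{-2})M\nu\qquad\text{and}\qquad|\mathcal I|\leq(M+4\delta^{-3}\bar\mu)\mu .
$$
Integrating \eqref{monot} with $\delta=\delta_0$ proves \eqref{ga}. With $\delta=C_1\bar\mu^{1/4}$ we get
$\int_J\mathcal D\leq C(\mu(T_1)+\mu(T_2))$. This proves \eqref{gb}, because
$|\frac d{dt}\iint mf|\leq C\delta\|m\|_{C^2}\mathcal D$ by Lemma \ref{quad}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mono}]
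Let $u$ be any critical solution and $N_j=1/\beta_j$. By (C1) there is a bounded nondecreasing
function $\rho$, with $\rho(0+)=0$, such that
\begin{equation}
\label{tight}
\iint\Big[\frac{\eta-\eta_j}K\Big]f(t)\,dx\,d\eta\leq\rho(N_j/K),\qquad t\in I_j,\ K>0.
\end{equation}
Fix $i<k$. Let $N$ and $\Delta$ be the maxima of $N_j$ and of $|\eta_j-\eta_i|$ over $i\leq j\leq k$.

We claim that $\Delta\leq CN$. Suppose that $\Delta=|\eta_l-\eta_i|>0$ and that
$\rho(\epsilon N/\Delta)\leq\epsilon^2$, where $\epsilon$ is small. Take $K=\Delta/\epsilon$ and
$\eta_*=\eta_i$. On $[t_i,t_l]$ we have $\bar\mu\leq M\epsilon+\epsilon^2$. Since
$|\omega(s)-\omega(s')|\leq2[s-s']$, the estimate \eqref{gb} with $m=\omega$ yields
$$
M\omega(\epsilon)-4\epsilon^2\leq C(M\epsilon+\epsilon^2)^{5/4}.
$$
This is false for a small $\epsilon$ depending only on $M$, and the claim follows.

We can therefore apply \eqref{ga} on $[t_i,t_k]$ with $\eta_*=\eta_i$ and $K$ a large fixed multiple of
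$N$. One has $K'd(p/K')\geq d(p)/K'$ for $K'\geq1$. Hence the contribution of $I_j$ to the left side of
\eqref{ga} is at least $N_j/K$ times $\iint D(v_j(t,x,\cdot))\,dx\,dt$, taken over the rescaled interval.
This integral is a positive lower semicontinuous function of $v_j(0)\in\mathcal M$, so it is bounded
below. Using also $N_k\sim N_{k-1}$, we obtain
$$
N\leq\sum_{j=i}^kN_j\leq CN\big(\rho(N_i/N)+\rho(N_k/N)\big).
$$
It follows first that $N\leq C(N_i+N_k)$, and then that
\begin{equation}
\label{ends}
\sum_{j=i}^kN_j\leq C(N_i+N_k).
\end{equation}

If $\inf_{j\geq0}N_j=0$, then \eqref{ends} gives $\sum_{j\geq i}N_j\leq CN_i$ for all $i$. Otherwise it
gives $\sum_{0\leq j\leq k}N_j\leq CN_k$ for all $k\geq0$. In both cases these sums vary geometrically, so
$(N_j)$ is contracting or expanding on $j\geq0$. By symmetry the same holds for $1/\alpha_j$. Applying
(C3) with $j_n\to+\infty$, we get a critical solution for which both statements hold on all of $\zz$.

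By (C2), $\eta_j$ converges at the end of $\zz$ where $1/\beta_j\to0$, and it lies within $C/\beta_j$ of
its limit. After a Galilean transformation, $|\eta_j|\leq C/\beta_j$ and likewise
$|\xi_j|\leq C/\alpha_j$. Then $|x_{j+1}-x_j|\leq C\alpha_j$ and $|y_{j+1}-y_j|\leq C\beta_j$. So, after a
translation, $|x_j|\leq C\alpha_j$ and $|y_j|\leq C\beta_j$. We may now replace these four parameters
and the phases by zero without losing compactness.
\end{proof}

\section{Regularity and decay}

\begin{proposition}
\label{reg}
Let $u$ be as in Proposition \ref{mono}. Then for $t\in I_j$ and $n\geq1$
\begin{equation}
\label{gs}
\alpha_j^n\|\partial_x^nu(t)\|_2+\beta_j^n\|\partial_y^nu(t)\|_2
+\alpha_j^{-n}\|x^nu(t)\|_2+\beta_j^{-n}\|y^nu(t)\|_2\leq(Cn)^n.
\end{equation}
Moreover, one of the sequences $(\alpha_j)$, $(\beta_j)$ is expanding and the other is contracting.
\end{proposition}

We begin with $\partial_y^nu$. Reversing time if necessary, we assume in the next two lemmas that
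$N_j=1/\beta_j$ is expanding. For $k\in\zz$ let $s_k$ be the first $t_j$ with $N_j\geq4^k$. The interval
$J_k=[s_k,s_{k+1}]$ is made of a bounded number (possibly zero) of the $I_j$, all with $N_j\sim4^k$.
Write $u^h(t,x,y)=u(t,x,y+h)$.

\begin{lemma}
\label{holder}
One has $\|(u^h-u)(s_k)\|_2\leq C(4^k|h|)^{3/8}$.
\end{lemma}

\begin{proof}
Let $\mu_K(t)=\iint[\eta/K]f(t)$. By \eqref{tight}, $\sup_{t\leq s_k}\mu_K(t)\leq\rho(C4^k/K)$, and
$\mu_K(t)\to0$ as $t\to\inf I$. Apply \eqref{gb} with $T_1\to\inf I$, $T_2=s_k$, and a fixed $m\geq0$ which
vanishes near $0$ and equals $1$ outside $(-1,1)$. If $K/4^k$ is large enough, we get
$$
\frac d{dK}\big(K\mu_K(s_k)\big)=\iint_{|\eta|\geq K}f(s_k)\leq\frac14\,\mu_K(s_k).
$$
Hence $\mu_K(s_k)\leq C(4^k/K)^{3/4}$ for all $K>0$. Finally, $\|u^h-u\|_2^2\leq4\mu_{1/|h|}$.
\end{proof}

\begin{lemma}
\label{lin}
There is $K_0$ such that the following holds, with $P_k$ the projection onto $|\eta|\leq K_04^k$. If
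$$
i\partial_tw+\partial_x\partial_yw=V_1w+V_2\bar w+e\ \text{ on }J_k,\qquad
|V_1|+|V_2|\leq3(|u|^2+|u^h|^2),
$$
and $\mathcal E=\|P_kw(s_k)\|_2+\|e\|_{L^{4/3}(J_k\times\rr^2)}$, then
$$
\|w(s_{k+1})\|_2\leq\tfrac32\|w(s_k)\|_2+C\mathcal E,\qquad
\|w\|_{Z(J_k)}\leq C\|w(s_k)\|_2+C\mathcal E.
$$
\end{lemma}

\begin{proof}
Let $w_0=S(t-s_k)(1-P_k)w(s_k)$. The potentials are bounded in $L^2(J_k\times\rr^2)$, so the Strichartz
estimates on a bounded number of subintervals give
$$
\|w-w_0\|_{Z(J_k)}\leq C\mathcal E+C\big\|(|u|^2+|u^h|^2)w_0\big\|_{L^{4/3}(J_k\times\rr^2)}.
$$
The map $\phi\mapsto VS(t)1_{\{|\eta|>K_0\}}\phi$, from $L^2$ to $L^{4/3}(\rr^3)$, has norm at most
$C\|V\|_{L^2(\rr^3)}$. By \eqref{smooth}, its norm is at most $C_VK_0^{-1/2}$ if $V\in C_0^\infty$. So the
norm tends to zero as $K_0\to\infty$, uniformly for $V$ in a compact subset of $L^2(\rr^3)$. By (C1),
scaling and translation in $y$, the last term above is at most $\frac12\|w(s_k)\|_2$ for large $K_0$.
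\end{proof}

\begin{proof}[Proof of Proposition \ref{reg}]
Let $A_n=\sup_k4^{-kn}\|\partial_y^nu\|_{Z(J_k)}$. Suppose that $A_0,\dots,A_{n-1}$ are finite, and set
$$
B_n=K_0^n+\sum_{\substack{n_1+n_2+n_3=n\\n_1,n_2,n_3<n}}\frac{n!}{n_1!n_2!n_3!}A_{n_1}A_{n_2}A_{n_3}.
$$
By the Leibniz rule, $w=\partial_y^{n-1}(u^h-u)/h$ satisfies the hypotheses of Lemma \ref{lin} with
$\mathcal E\leq C4^{kn}B_n$. For fixed $h$, we have $(3/2)^{-k}\|w(s_k)\|_2\to0$ as $k\to-\infty$. For
$n=1$ this follows from Lemma \ref{holder}, since $4^{3/8}>3/2$, and for $n\geq2$ from $A_{n-1}<\infty$.
Iterating Lemma \ref{lin} from $-\infty$, we get
$$
\|w(s_k)\|_2\leq CB_n\sum_{i<k}(3/2)^{k-i}4^{in}\leq C4^{kn}B_n.
$$
Letting $h\to0$ gives $A_n\leq CB_n$, with $C$ independent of $n$. Thus, for $z>0$, the sums
$\Sigma_n=\sum_{l=1}^nA_lz^l/l!$ satisfy
$$
\Sigma_n\leq C\big(e^{K_0z}-1+3A_0\Sigma_{n-1}^2+\Sigma_{n-1}^3\big),\qquad\Sigma_0=0,
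$$
and they stay bounded if $z$ is small. This proves the bound for $\partial_y^nu$, and by symmetry the one
for $\partial_x^nu$.

Next let $Y(t)=\iint\min(|x|,R)^{2n}f$. By \eqref{kinetic}, $\Lambda_1=0$ and H\"older's inequality,
$$
\big|(Y^{1/2n})'(t)\big|\leq\|\partial_y^nu(t)\|_2^{1/n}\leq Cn/\beta_j,\qquad t\in I_j.
$$
So $Y^{1/2n}$ varies by at most $Cn\alpha_j$ on $I_j$. It tends to zero at the end of $I$ where
$\alpha_j\to0$. Summing the geometric series and letting $R\to\infty$ gives the bound for $x^nu$. The one
for $y^nu$ is symmetric.

Finally, suppose that both sequences are of the same type. After a time reversal both are expanding.
Since $\Lambda_1=\Lambda_\eta=0$, the function $V(t)=\|xu(t)\|_2^2>0$ satisfies
$$
V'=2\iint x\eta f,\qquad V''=2\iint\eta^2f.
$$
By the Cauchy--Schwarz inequality, $\sqrt V$ is convex and $|(\sqrt V)'|\leq C/\beta_j$, which tends to
zero as $j\to+\infty$. Hence $\sqrt V$ is nonincreasing. This is impossible, because
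$\sqrt V\leq C\alpha_j\to0$ as $j\to-\infty$.
\end{proof}

\section{The complex dilation}

From now on we write $\xi=a+ib$ for a complex frequency.

\begin{proposition}
\label{sector}
Let $u$ be as in Proposition \ref{mono}, with $(\alpha_j)$ expanding and $(\beta_j)$ contracting. For
$t\in I_j$ and $\eta\in\rr$, the function $\hat u(t,\cdot,\eta)$ extends holomorphically to a neighborhood of
$\{|b|\leq c(\alpha_j^{-1}+|a|)\}$. The extension is continuous in $(t,\xi,\eta)$, and
\begin{equation}
\label{secb}
|\hat u(t,\xi,\eta)|\leq C(\alpha_j\beta_j)^{1/2}\la\alpha_ja\ra^{-2}\la\beta_j\eta\ra^{-2}.
\end{equation}
\end{proposition}

We consider $v_j=(\alpha_j\beta_j)^{1/2}u(t_j+\alpha_j\beta_jt,\alpha_jx,\beta_jy)$ on the interval
corresponding to $I_{j-1}\cup I_j\cup I_{j+1}$. By \eqref{gs}, $v_j(t)$ is holomorphic and bounded in a
fixed complex strip around $\rr^2$, and $e^{c(|x|+|y|)}v_j(t)$ is bounded in $L^2$. We interpolate on unit
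squares, use the equation for the time derivatives, and use the two constants theorem for complex $x$.
With a smaller $c$, this gives
\begin{equation}
\label{point}
\begin{aligned}
&|\partial_{t,x,y}^\gamma v_j(t,x,y)|\leq C_\gamma e^{-c(|x|+|y|)},\\
&|v_j(t,z,y)|\leq Ce^{-c(|z|+|y|)}\qquad\text{for }|\im z|\leq c.
\end{aligned}
\end{equation}

Extend $u$ by zero to $t\notin I$, and write $u(x)$ for the function $u(\cdot,x,\cdot)$ of $(t,y)\in\rr^2$.
We shall use the norms
$$
\|w\|_{E}=\sup_{x\neq0}|x|^{1/4}\|w(x)\|_{L^4_{t,y}},\qquad
\|e\|_{E'}=\sup_{x\neq0}|x|^{3/4}\|e(x)\|_{L^{4/3}_{t,y}},
$$
so that $\|w_1w_2w_3\|_{E'}\leq\prod\|w_l\|_E$. Each dyadic interval contains a bounded number of the
$\alpha_j$. Hence \eqref{point} and (C2) imply
\begin{equation}
\label{inE}
\|u(x)\|_4^4\leq C\sum_j\alpha_j^{-1}e^{-c|x|/\alpha_j}\leq\frac C{|x|},
\end{equation}
\begin{equation}
\label{norad}
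\|u(x)\|_2^2\leq C\sum_j\beta_je^{-c|x|/\alpha_j}\longrightarrow0\qquad\text{as }|x|\to\infty.
\end{equation}
The second statement expresses the absence of radiation.

Let $(\tau,\eta)$ be dual to $(t,y)$, and let $\Pi^\pm$ be the projection onto $\pm\tau\eta>0$. For $z\neq0$
with $\pm\im z\leq0$, let $\Gamma^\pm(z)$ be the multiplier with symbol
$$
(i\eta)^{-1}e^{-iz\tau/\eta}\,1_{\{\pm\tau\eta>0\}}.
$$

\begin{lemma}
\label{lateral}
The operators $\Gamma^\pm(z):L^{4/3}(\rr^2)\to L^4(\rr^2)$ have norm at most $C|z|^{-1/2}$. They are strongly
continuous in $z\neq0$, and holomorphic in the open half plane. For $x\neq0$,
\begin{equation}
\label{duh}
\Pi^\pm u(x)=\int_{-\infty}^x\Gamma^\pm(x-x')F(u(x'))\,dx'=-\int_x^\infty\Gamma^\pm(x-x')F(u(x'))\,dx'.
\end{equation}
\end{lemma}

\begin{proof}
Let $z$ be real and let $\psi$ be a dyadic cutoff. The multiplier $\eta^{-1}\psi(\eta/N)e^{-iz\tau/\eta}$ has
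norm at most $C/N$ on $L^2$. Integration in $\tau$ produces $\delta(t-z/\eta)$, so its kernel has modulus
$C|t|^{-1}|\psi(z/(tN))|\leq CN/|z|$. By interpolation its norm from $L^{4/3}$ to $L^4$ is at most
$C|z|^{-1/2}$. Since $4/3<2<4$, the Littlewood--Paley inequality in $y$ allows us to sum in $N$. The
projections $\Pi^\pm$ are bounded on $L^4$, so the bound holds for real $z$.

For complex $z$, the symbol is the Poisson integral of its boundary values, and the Poisson integral of
$|s|^{-1/2}$ is at most $C|z|^{-1/2}$. Continuity and holomorphy are clear on the dense class $\mathcal T$ of
functions with Fourier transform in $C_0^\infty(\{\tau\eta\neq0\})$.

By \eqref{proper}, $u(t)\rightharpoonup0$ at both ends of $I$, and $F(u)\in E'$ is locally integrable. So
\eqref{eq} holds in distributions on all of $\rr^3$. For $\varphi\in\mathcal T$ it gives
$$
\frac d{dx'}\big\la e^{-i(x-x')\tau/\eta}\Pi^\pm u(x'),\varphi\big\ra
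=\big\la\Gamma^\pm(x-x')F(u(x')),\varphi\big\ra .
$$
The right side is integrable in $x'$, because
\begin{equation}
\label{beta}
\int|x-x'|^{-1/2}|x'|^{-3/4}dx'=C|x|^{-1/4}.
\end{equation}
The pairing on the left is continuous for $x'\neq0$, and it tends to zero as $|x'|\to\infty$ by \eqref{norad}.
This proves \eqref{duh}.
\end{proof}

\begin{lemma}
\label{dil}
Let $u_\lambda(x)=u(\lambda x)$. There is $r>0$ such that, for each $x\neq0$, the map
$\lambda\mapsto u_\lambda(x)\in L^4(\rr^2)$ extends holomorphically to $|\lambda-1|<r$, with
$\|u_\lambda\|_E\leq C$.
\end{lemma}

\begin{proof}
Let $\mathbb D_r^\pm=\{|\lambda-1|\leq r,\ \pm\im\lambda\geq0\}$, with $r\leq1/2$. For $\lambda\in\mathbb D_r^\pm$
define
$$
\mathcal G_\lambda^\pm e(x)=\lambda\int_{-\infty}^x\Gamma^\mp(\lambda(x-x'))e(x')\,dx'
-\lambda\int_x^\infty\Gamma^\pm(\lambda(x-x'))e(x')\,dx',
$$
and $\mathcal H^\pm_\lambda e=\overline{\mathcal G^\mp_{\bar\lambda}\bar e}$. Let $E(\mathbb D_r^\pm)$ be the
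Banach space of bounded measurable families $w_\lambda\in E$, $\lambda\in\mathbb D_r^\pm$, such that for each
$x\neq0$ the map $\lambda\mapsto w_\lambda(x)\in L^4$ is continuous, and holomorphic in the interior. Define
$E'(\mathbb D^\pm_r)$ similarly. By Lemma \ref{lateral}, \eqref{beta} and dominated convergence,
$\mathcal G^\pm$ and $\mathcal H^\pm$ map $E'(\mathbb D_r^\pm)$ to $E(\mathbb D_r^\pm)$, with norm independent
of $r$. For real $\lambda$, \eqref{duh} gives, \emph{for both signs},
\begin{equation}
\label{both}
u_\lambda=\mathcal G_\lambda^\pm F(u_\lambda),\qquad
\bar u_\lambda=\mathcal H_\lambda^\pm\overline{F(u_\lambda)}.
\end{equation}

Fix a small $\epsilon>0$. Let $\chi$ be the characteristic function of
$\bigcup_j\{t\in I_j,\ |x|\leq R\alpha_j\}$. As in \eqref{inE}, we can fix $R$ so large that
$\|(1-\chi)u_\lambda\|_E\leq\epsilon$ for $1/2\leq\lambda\leq3/2$. By \eqref{point}, $\chi u_\lambda$ and
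$\chi\bar u_\lambda$ extend holomorphically to $|\lambda-1|\leq r_0=c/R$, with bounded norms in $E$. Hence
$$
h_\lambda=(1-\chi)\mathcal G_\lambda^\pm\big(\chi F(u_\lambda)\big),\qquad
h^*_\lambda=(1-\chi)\mathcal H_\lambda^\pm\big(\chi\overline{F(u_\lambda)}\big)
$$
extend to elements of $E(\mathbb D_{r_0}^\pm)$. By \eqref{both}, for real $\lambda$ the pair
$(1-\chi)(u_\lambda,\bar u_\lambda)$ solves the system
\begin{equation}
\label{fix}
\begin{cases}
w=h_\lambda+(1-\chi)\mathcal G_\lambda^\pm(w^2w^*),\\
w^*=h^*_\lambda+(1-\chi)\mathcal H_\lambda^\pm((w^*)^2w).
\end{cases}
\end{equation}
In particular $\|h_\lambda\|_E,\|h^*_\lambda\|_E\leq2\epsilon$ for real $\lambda$. By the two constants theorem,
applied for each $x$, these norms are at most $3\epsilon$ on $\mathbb D_r^\pm$ for some $r<r_0$.

If $\epsilon$ is small, \eqref{fix} is solved by contraction in the ball of radius $4\epsilon$ of
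$E(\mathbb D_r^\pm)^2$. For each real $\lambda$ the solution in the corresponding ball of $E^2$ is unique, so
$w=(1-\chi)u_\lambda$ there. The extensions to the two half discs thus agree on the diameter, and Morera's
theorem joins them. Adding $\chi u_\lambda$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sector}]
The norm of $E$ is invariant under both scalings. By Lemma \ref{dil} and \eqref{point}, $v_j$ is a bounded
holomorphic function of $z$, with values in $L^4_{t,y}$, on a region
$$
\Sigma_c=\{|\im z|<c(1+|\re z|)\}.
$$
For a smooth cutoff $\varphi(t,y)$, supported in our time interval, consider
$$
\Psi(z)=\iint e^{-i(t\tau+y\eta)}\varphi(t,y-y')v_j(t,z,y)\,dt\,dy.
$$
It is bounded on $\Sigma_c$, uniformly in $\tau,\eta,y'$. On the real axis it is at most
$C_Ne^{-c(|z|+|y'|)}(1+|\tau|+|\eta|)^{-N}$ for every $N$. Apply the two constants theorem on the half discs of
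center $x\in\rr$ and radius $c(1+|x|)/4$. It shows that the same bounds hold on $\Sigma_c$, after decreasing $c$.
By Fourier inversion and Cauchy's estimates, all derivatives of $v_j(t,z,y)$ are $O(e^{-c(|z|+|y|)})$ for
$z\in\Sigma_c$ and $t$ corresponding to $I_j$, again with a smaller $c$.

We may now rotate the $x$-contour in the integral defining $\hat v_j$ to $e^{-i\theta}\rr$, for any small
$|\theta|$. This continues $\hat v_j$ to the strips $|\im(e^{-i\theta}\xi)|<c/2$. Their union contains a region
$|b|\leq c'(1+|a|)$. Integration by parts gives $|\hat v_j|\leq C\la\xi\ra^{-2}\la\eta\ra^{-2}$ there, which is
\eqref{secb} after rescaling.
\end{proof}

\section{The uniqueness argument}

Start from the solution of Proposition \ref{mono}, and choose $j_n\in[-n,n]$ maximizing $\alpha_j\beta_j$ on that
range. At least $n$ indices of the range lie on one side of $j_n$. By (C3) and possibly a time reversal, we get a
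solution as in Proposition \ref{mono} with
$$
t_0=0,\qquad|I_j|\leq C\quad\text{for }j\leq0.
$$
By Proposition \ref{reg}, after exchanging $x$ and $y$ if necessary, $(\alpha_j)$ is expanding and $(\beta_j)$ is
contracting. We fix this solution $u$, and prove the following.

\begin{proposition}
\label{half}
For each $\eta\in\rr$, the function $\hat u(t_{-1},\cdot,\eta)$ extends holomorphically to the half plane $b>0$, and
there
$$
|\hat u(t_{-1},\xi,\eta)|\leq\exp\big(C(1+b)\log(2+b)\big).
$$
\end{proposition}

We first record what Proposition \ref{sector} gives. For $j\leq0$ we have $|t_j|\leq C|j|$,
$\alpha_j\leq Ce^{-c|j|}$, and $|\log\alpha_j|+|\log\beta_j|\leq C(1+|j|)$. Hence there is $\sigma\in(0,1)$ with the
following property. For every large $R$ there is $T_R\in I$, with $-C\log R\leq T_R<t_{-1}$, such that $\hat u$ is
holomorphic in $\xi$ and
\begin{equation}
\label{known}
|\hat u(t,\xi,\eta)|\leq A\la a\ra^{-2}\la\eta\ra^{-2},\qquad A=R^C,
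\end{equation}
on the two sets
\begin{equation}
\label{sets}
\begin{aligned}
&\{T_R\leq t\leq0,\ \ 0\leq b\leq k_0(a)\},\qquad k_0(a)=\sigma(1+|a|),\\
&\{t=T_R,\ \ 0\leq b\leq R+\sigma|a|\}.
\end{aligned}
\end{equation}
In this section constants $C$, $c$ are independent of $R$.

Fix $p\in(1,2)$ with $\cot(\pi/2p)<\sigma$, and define
$$
q(\xi)=\frac{\re\,(-i\xi)^p}b,\qquad b>0.
$$
This function is smooth and homogeneous of degree $p-1$. By the choice of $p$,
\begin{equation}
\label{cone}
q(\xi)\sim|\xi|^{p-1},\qquad|\nabla q(\xi)|\leq Cq(\xi)/|\xi|\qquad\text{for }b\geq\sigma|a|.
\end{equation}

\begin{lemma}
\label{geom}
For $r>0$ there are functions $k_r\geq\max(k_0,r)$ such that, for $b>0$,
$$
b<k_r(a)\quad\Longleftrightarrow\quad b<k_0(a)\ \text{ or }\ q(\xi)<r^{p-1}.
$$
They are uniformly Lipschitz in $a$. They are nondecreasing and continuous in $r\geq0$, uniformly in $a$, and
$k_r(a)=k_0(a)$ unless $|a|+k_r(a)\leq Cr$. Moreover, there is $\gamma=\gamma(R)>0$ such that
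\begin{equation}
\label{gap}
k_r(a+a')+\gamma\leq k_r(a)+k_r(a'),\qquad a,a'\in\rr,\quad0\leq r\leq R.
\end{equation}
\end{lemma}

\begin{proof}
Write $q=b^{p-1}Q(a/b)$, with $Q(s)=\re\,(1-is)^p$. The function $Q$ is even and negative for large $s$. Also
$Q(0)=1$ and $Q'(s)=p\im\,(1-is)^{p-1}<0$ for $s>0$. So $\partial_bq>0$ where $q>0$, and the equation $q=r^{p-1}$
defines a smooth graph
$$
b=\kappa_r(a)=r\kappa_1(a/r),\qquad\kappa_r(0)=r,
$$
which is even and increasing in $|a|$. From $Q(a/\kappa_r)=(r/\kappa_r)^{p-1}$ we see that $\kappa_r(a)/|a|$ is
strictly decreasing in $|a|$. In particular $0\leq\kappa_1'(a)\leq\kappa_1(1)$ for $a\geq1$, so $\kappa_1$ is
Lipschitz. Put $k_r=\max(k_0,\kappa_r)$. In view of \eqref{cone}, all statements except \eqref{gap} follow. Note that
$k_r=k_0$ for small $r$.

Each $k_r$ is positive, even and increasing in $|a|$, and $k_r(a)/|a|$ is strictly decreasing in $|a|$. Therefore
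$k_r(a)+k_r(a')-k_r(a+a')>0$. For $r\leq R$ this difference is at least $\sigma$ if $|a+a'|>CR$, and also if
$|a+a'|\leq CR$ and $|a|$ is large enough. The remaining set of $(r,a,a')$ is compact.
\end{proof}

The gap in \eqref{gap} makes the nonlinear term holomorphic on a larger set than the solution, by the next lemma.

\begin{lemma}
\label{conv}
Let $\ell_1,\ell_2,\ell_3$ be Lipschitz functions with positive infimum, such that
$\ell_3(a+a')\leq\ell_1(a)+\ell_2(a')$. Let $X\geq0$ and $0<c_l<\inf\ell_l$. For $l=1,2$, let $\varphi_l$ be
holomorphic on $\{0<b<\ell_l(a)\}$, with $|\varphi_l|\leq e^{X(b-c_l)_+}\la a\ra^{-2}$. Then the convolution
$\int\varphi_1(\zeta)\varphi_2(\xi-\zeta)\,d\zeta$, defined for small $b$ by a horizontal contour, extends
holomorphically to $\{0<b<\ell_3(a)\}$. It is bounded there by
$$
Ce^{X(b-c_1-c_2)_+}\la a\ra^{-2},
$$
where $C$ depends only on the Lipschitz constant of $\ell_1$.
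\end{lemma}

\begin{proof}
We integrate over graphs $\zeta=a'+ib_1(a')$, with $b_1$ bounded and Lipschitz. Call $b_1$ admissible for $\xi$ if
the four functions $b_1$, $\ell_1-b_1$, $b-b_1$ and $\ell_2(a-\cdot)-(b-b_1)$ have positive infimum. The admissible
functions form a convex set, so by Cauchy's theorem they all give the same integral. An admissible function remains
so for nearby $\xi$, so the integral is holomorphic wherever one exists.

If $b\leq c_1+c_2$, take $b_1=bc_1/(c_1+c_2)$. If $c_1+c_2<b<\ell_3(a)$, take
$b_1=\min(\ell_1-\epsilon,\,b-c_2)$ with $\epsilon>0$ small. This function is admissible, with $b_1\geq c_1$ and
$b-b_1\geq c_2$. In both cases the integrand is at most $e^{X(b-c_1-c_2)_+}\la a'\ra^{-2}\la a-a'\ra^{-2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{half}]
Fix a large $R$. For $0\leq L\leq R^{1/2}$ let $r(L,t)=L|t|^{1/(p-1)}$ and
$$
\Omega_L=\{(t,\xi):\ T_R\leq t\leq0,\ \ 0<b<k_{r(L,t)}(a)\}.
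$$
Here $r(L,t)\leq CR^{1/2}(\log R)^{1/(p-1)}$. So, by \eqref{cone}, the points of $\Omega_L$ with $b\geq k_0(a)$
satisfy $|\xi|\leq R$. In particular, the section of $\Omega_L$ at $t=T_R$ lies in the second set of \eqref{sets}.
Let $X=C_0\log R$, with $C_0$ chosen below, and consider the following statement.

$(P_L)$ The function $\hat u$ extends continuously to $\Omega_L\times\rr$, holomorphically in $\xi$, and
\begin{equation}
\label{ind}
|\hat u(t,\xi,\eta)|\leq Ae^{X(b-\sigma/3)_+}\la a\ra^{-2}\la\eta\ra^{-2}.
\end{equation}

By \eqref{known}, $(P_0)$ holds. By Lemma \ref{geom}, there is $\epsilon=\epsilon(R)>0$ such that
$k_{r(L',t)}\leq k_{r(L,t)}+\gamma$ on $[T_R,0]$ whenever $L<L'\leq\min(L+\epsilon,R^{1/2})$. We shall show that then
$(P_L)$ implies $(P_{L'})$.

\underline{Extension.} The Fourier transform of $\bar u$ is $\overline{\hat u(t,-\bar\xi,-\eta)}$, and it also
satisfies $(P_L)$. Apply Lemma \ref{conv} twice, using \eqref{gap}, and convolve in $\eta$. We find that
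$\hat F=\widehat{F(u)}$ extends to $\Omega_{L'}\times\rr$, holomorphically in $\xi$, with
\begin{equation}
\label{Fb}
|\hat F(t,\xi,\eta)|\leq CA^3e^{X(b-\sigma)_+}\la\eta\ra^{-2}.
\end{equation}
The extension is continuous, since the contours can be kept fixed locally in $(t,\xi)$. The sections of
$\Omega_{L'}$ grow as $t$ decreases. Hence Duhamel's formula
\begin{equation}
\label{duhamel}
e^{it\xi\eta}\hat u(t,\xi,\eta)=e^{iT_R\xi\eta}\hat u(T_R,\xi,\eta)
-i\int_{T_R}^te^{it'\xi\eta}\hat F(t',\xi,\eta)\,dt'
\end{equation}
defines the required extension of $\hat u$ to $\Omega_{L'}\times\rr$.

\underline{Estimate.} Fix $(t,\xi)\in\Omega_{L'}$ and $\eta\in\rr$. If $b\leq k_0(a)$, then \eqref{ind} follows from
\eqref{known}. Otherwise $0<q(\xi)<(L')^{p-1}|t|$. Put
$$
\lambda=\frac{|t|}{q(\xi)},\qquad T(\zeta)=-\lambda q(\zeta),\qquad
\mathcal U=\{\zeta:\ \im\zeta\geq k_0(\re\zeta),\ T(\zeta)\geq T_R\}.
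$$
Then $T(\xi)=t$ and $\xi\in\mathcal U$. For $\zeta\in\mathcal U$ we have $q(\zeta)<(L')^{p-1}|T(\zeta)|$, so
$(T(\zeta),\zeta)\in\Omega_{L'}$. Thus $\mathcal U$ is a compact subset of $\{|\zeta|\leq R,\ \im\zeta\geq\sigma\}$.
By \eqref{cone}, $|\nabla T|\leq C\log R$ on $\mathcal U$. If $\zeta\in\partial\mathcal U$, then $(T(\zeta),\zeta)$
belongs to one of the sets \eqref{sets}.

By the definition of $q$, the factor
$$
\Theta(\zeta)=\exp\big(iT(\zeta)\zeta\eta-\lambda\eta(-i\zeta)^p\big)
$$
has modulus one, for every real $\eta$. Define
$$
H(\zeta)=e^{iX\zeta}\,\Theta(\zeta)\,\hat u(T(\zeta),\zeta,\eta).
$$
The function in \eqref{duhamel} is holomorphic in the frequency for fixed time. So the chain rule gives
$$
\bar\partial H(\zeta)=-i\,\bar\partial T(\zeta)\,e^{iX\zeta}\,\Theta(\zeta)\,\hat F(T(\zeta),\zeta,\eta).
$$
From \eqref{known} and \eqref{Fb} we obtain
$$
\sup_{\partial\mathcal U}|H|\leq Ae^{-X\sigma}\la\eta\ra^{-2},\qquad
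\sup_{\mathcal U}|\bar\partial H|\leq C(\log R)A^3e^{-X\sigma}\la\eta\ra^{-2}.
$$
The Cauchy transform of $1_{\mathcal U}\bar\partial H$ is continuous and bounded by $CR\sup|\bar\partial H|$.
Subtracting it from $H$ and using the maximum principle, we get
$|H(\xi)|\leq CR^2A^3e^{-X\sigma}\la\eta\ra^{-2}$. Since $|a|\leq R$, this means that
$$
|\hat u(t,\xi,\eta)|\leq\big(CR^4A^2e^{-2X\sigma/3}\big)\,Ae^{X(b-\sigma/3)}\la a\ra^{-2}\la\eta\ra^{-2}.
$$
The first factor is at most $1$ if $C_0$ is large, independently of $R$ and $L$. This proves $(P_{L'})$.

After finitely many steps we reach $L=R^{1/2}$. Since $k_r\geq r$, the function $\hat u(t_{-1},\cdot,\eta)$ is
holomorphic for $0<b<cR^{1/2}$, and bounded there by $R^Ce^{C_0b\log R}$. The proposition follows by taking
$R=C(2+b)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\eta$. By \eqref{known}, $\hat u(t_{-1},\cdot,\eta)$ is bounded on $\{0\leq b\leq k_0(a)\}$. The rest of the upper
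half plane is a sector of opening less than $\pi$. By Proposition \ref{half} and the Phragm\'en--Lindel\"of theorem,
the function is bounded in that sector too. Its boundary values are in $L^2(\rr)$, so it belongs to the Hardy space
$H^2$ of the upper half plane. By the Paley--Wiener theorem, $u(t_{-1},x,y)=0$ for $x>0$. But $u(t_{-1})$ is real
analytic by \eqref{gs}, so it vanishes identically. This contradicts $\|u(t_{-1})\|_2^2=M>0$.

Hence $M=\infty$, and, as explained in Section 2, the theorem follows.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{An} S. Angenent, {\em Nonlinear analytic semiflows},
Proc. Roy. Soc. Edinburgh Sect. A {\bf 115} (1990), 91--107.

\bibitem{Bo} J.-M. Bony, {\em Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de
Boltzmann, en dimension 1 d'espace}, Journ\'ees \'Equations aux D\'eriv\'ees Partielles (1987).

\bibitem{Ca} T. Cazenave, {\em Semilinear Schr\"odinger equations}, Courant Lecture Notes {\bf 10}, A.M.S. (2003).

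\bibitem{CaWe} T. Cazenave, F. B. Weissler, {\em Asymptotically self-similar global solutions of the nonlinear
Schr\"odinger and heat equations}, Math. Z. {\bf 228} (1998), 83--120.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, {\em Global existence and scattering
for rough solutions of a nonlinear Schr\"odinger equation on $\rr^3$},
Comm. Pure Appl. Math. {\bf 57} (2004), 987--1014.

\bibitem{Do1} B. Dodson, {\em Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger
equation with mass below the mass of the ground state}, Adv. Math. {\bf 285} (2015), 1589--1618.

\bibitem{Do2} B. Dodson, {\em Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear
Schr\"odinger equation when $d=2$}, Duke Math. J. {\bf 165} (2016), 3435--3516.

\bibitem{DoMaPaSp} B. Dodson, J. L. Marzuola, B. Pausader, D. P. Spirn, {\em The profile decomposition for the
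hyperbolic Schr\"odinger equation}, Illinois J. Math. {\bf 62} (2018), 293--320; corrected version, arXiv:1708.08014.

\bibitem{GhSa1} J.-M. Ghidaglia, J.-C. Saut, {\em Nonelliptic Schr\"odinger equations},
J. Nonlinear Sci. {\bf 3} (1993), 169--195.

\bibitem{GhSa2} J.-M. Ghidaglia, J.-C. Saut, {\em Nonexistence of travelling wave solutions to nonelliptic
nonlinear Schr\"odinger equations}, J. Nonlinear Sci. {\bf 6} (1996), 139--145.

\bibitem{Gl} J. Glimm, {\em Solutions in the large for nonlinear hyperbolic systems of equations},
Comm. Pure Appl. Math. {\bf 18} (1965), 697--715.

\bibitem{IfPiTa} M. Ifrim, B. Pineau, D. Tataru, {\em Global solutions for cubic quasilinear ultrahyperbolic
Schr\"odinger flows}, preprint (2025).

\bibitem{IfTa} M. Ifrim, D. Tataru, {\em Global solutions for 1D cubic defocusing dispersive equations: Part I},
Forum Math. Pi {\bf 11} (2023), e31.

\bibitem{IoKe} A. D. Ionescu, C. E. Kenig, {\em Low-regularity Schr\"odinger maps},
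Differential Integral Equations {\bf 19} (2006), 1271--1300.

\bibitem{KeMe} C. E. Kenig, F. Merle, {\em Global well-posedness, scattering and blow-up for the energy-critical,
focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. {\bf 166} (2006), 645--675.

\bibitem{KePoRoVe} C. E. Kenig, G. Ponce, C. Rolvung, L. Vega, {\em The general quasilinear ultrahyperbolic
Schr\"odinger equation}, Adv. Math. {\bf 206} (2006), 402--433.

\bibitem{KePoVe1} C. E. Kenig, G. Ponce, L. Vega, {\em Smoothing effects and local existence theory for the
generalized nonlinear Schr\"odinger equations}, Invent. Math. {\bf 134} (1998), 489--545.

\bibitem{KePoVe2} C. E. Kenig, G. Ponce, L. Vega, {\em On unique continuation for nonlinear Schr\"odinger equations},
Comm. Pure Appl. Math. {\bf 56} (2003), 1247--1262.

\bibitem{KiTaVi} R. Killip, T. Tao, M. Visan, {\em The cubic nonlinear Schr\"odinger equation in two dimensions with
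radial data}, J. Eur. Math. Soc. {\bf 11} (2009), 1203--1258.

\bibitem{MaMeTa} J. L. Marzuola, J. Metcalfe, D. Tataru, {\em Quasilinear Schr\"odinger equations III: large data and
short time}, Arch. Ration. Mech. Anal. {\bf 242} (2021), 1119--1175.

\bibitem{NaReTa} A. Nachman, I. Regev, D. Tataru, {\em A nonlinear Plancherel theorem with applications to global
well-posedness for the defocusing Davey--Stewartson equation and to the inverse boundary value problem of Calder\'on},
Invent. Math. {\bf 220} (2020), 395--451.

\bibitem{PiTa} B. Pineau, M. A. Taylor, {\em Low regularity solutions for the general quasilinear ultrahyperbolic
Schr\"odinger equation}, arXiv:2310.19221.

\bibitem{PlVe} F. Planchon, L. Vega, {\em Bilinear virial identities and applications},
Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 42} (2009), 261--290.

\bibitem{RoVa} K. M. Rogers, A. Vargas, {\em A refinement of the Strichartz inequality on the saddle and applications},
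J. Funct. Anal. {\bf 241} (2006), 212--231.

\bibitem{SaWa} J.-C. Saut, Y. Wang, {\em On the hyperbolic nonlinear Schr\"odinger equations},
Adv. Contin. Discrete Models (2024), Article 15.

\bibitem{TaViZh} T. Tao, M. Visan, X. Zhang, {\em Minimal-mass blowup solutions of the mass-critical NLS},
Forum Math. {\bf 20} (2008), 881--919.

\bibitem{To1} N. Totz, {\em A justification of the modulation approximation to the 3D full water wave problem},
Comm. Math. Phys. {\bf 335} (2015), 369--443.

\bibitem{To2} N. Totz, {\em Global well-posedness of 2D non-focusing Schr\"odinger equations via rigorous modulation
approximation}, arXiv:1512.06175.

\bibitem{Wa} J. Wang, {\em A new proof of global well-posedness for the mass-critical nonlinear Schr\"odinger equation
and its extension to Hamiltonian systems}, arXiv:2611.41180.

\bibitem{Za} V. E. Zakharov, {\em Stability of periodic waves of finite amplitude on the surface of a deep fluid},
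J. Appl. Mech. Tech. Phys. {\bf 9} (1968), 190--194.

\end{thebibliography}
\end{document}
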